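\documentclass[reqno,12pt]{amsart}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\psum}{\sideset{}{'}\sum}

\begin{document}

\title[Inverse relations and $q$-analogues of $\zeta(5)$]
{Inverse relations and the irrationality\\
of some $\boldsymbol q$-analogues of $\boldsymbol{\zeta(5)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $U_0=0$, $U_1=1$ and $U_{k+1}=PU_k-U_{k-1}$, where $P$ is an integer
with $|P|\ge3$. We prove that $1$, $\sum U_k^{-1}$, $\sum U_k^{-3}$ and
$\sum U_k^{-5}$ are linearly independent over $\Q$. In particular, the sum
of the reciprocal fifth powers of the Fibonacci numbers of even index is
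irrational. We obtain a similar result for the $q$-zeta values of weights
$3$, $5$ and $7$ at real quadratic units of norm one. The proofs rest on a
matrix of $q$-integrals whose entries are expanded by inverse relations.
\end{abstract}

\maketitle

\section{Introduction}

The values of Riemann's zeta function at the odd integers have long been
a test for methods in irrationality theory. Ap\'ery~\cite{Ap} dealt with
$\zeta(3)$, and a proof for $\zeta(5)$ was given only this year, by
Fauzan~\cite{Fa}. These numbers belong to a one-parameter family. For an
integer $P$ with $|P|\ge2$, put
\begin{equation}\label{ZP}
Z_P(s)=\sum_{k=1}^\infty\frac1{U_k^s},\qquad
U_0=0,\quad U_1=1,\quad U_{k+1}=PU_k-U_{k-1}.
\end{equation}
If $P=2$, then $U_k=k$ and $Z_2(s)=\zeta(s)$. If $|P|\ge3$ and
$P=q+1/q$, then $U_k$ is the symmetric $q$-analogue of $k$.
For $P=3$ it is the Fibonacci number $F_{2k}$.

Let $|P|\ge3$. For even $s$, Duverney, Nishioka, Nishioka and
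Shiokawa~\cite{DNNS} deduced from Nesterenko's theorem~\cite{Ne} that
$Z_P(s)$ is transcendental. They also proved that $\sum_kF_{2k-1}^{-s}$
is transcendental for every positive integer $s$. For $s=1$, irrationality
results go back to Andr\'e-Jeannin's theorem on $\sum_k1/F_k$, see
\cite{AJ,Pr}. The irrationality of $Z_P(s)$ for odd $s\ge3$ is the
counterpart of the problem of the odd zeta values, and we know of no
published result that decides it for any such $s$. The situation is similar
for the $q$-zeta values
\begin{equation}\label{zq}
\zeta_q(s)=\sum_{r=1}^\infty\frac{r^{s-1}q^r}{1-q^r}.
\end{equation}
When $1/q$ is an integer greater than $1$, it is known that $1$,
$\zeta_q(1)$, $\zeta_q(2)$ are linearly independent over $\Q$ \cite{PV},
and that at least one of $\zeta_q(3)$, $\zeta_q(5)$, $\zeta_q(7)$,
$\zeta_q(9)$ is irrational \cite{JM}, which refines \cite{KRZ}.

In this paper we settle the problem for $Z_P(5)$, for every $P$ with
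$|P|\ge3$, in the stronger form of linear independence
(Theorem~\ref{th1}). A companion result (Theorem~\ref{th2}) reaches
weight $7$. As special cases, the number
\begin{equation}\label{spec1}
\sum_{k=1}^\infty\frac1{F_{2k}^5}
=1+\frac1{3^5}+\frac1{8^5}+\frac1{21^5}+\cdots=1.0041459\dots
\end{equation}
is irrational, and so are
\begin{equation}\label{spec2}
\sum_{k=1}^\infty\frac{L_k}{F_k^5}\qquad\text{and}\qquad
\sum_{k=1}^\infty\frac{(-1)^kL_k}{F_k^7},
\end{equation}
where $L_k$ denotes the $k$th Lucas number.

The very-well-poised series of \cite{KRZ,JM} do not isolate such numbers,
since the small linear forms they produce involve several odd weights at
once. We use Hankel determinants instead. Their use for $q$-series is due
to B\'ezivin~\cite{Be}, and was developed in \cite{KRVZ,Zu}. From
\cite{KRVZ} we take the idea of finding cyclotomic factors by expanding at
roots of unity. Our determinant is modelled on Fauzan's, in which a linear
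functional is applied to rational functions with many simple poles at the
points $-k^2$; here the poles are at $q^{2k}+q^{-2k}$. For other
developments of Fauzan's method, see \cite{FLSZ,La}. No result of these
papers is needed below.

The main difficulty is to bound the denominator of the determinant sharply,
as there is less than one percent to spare. For this we use Newton bases and
partial fraction expansions, deriving the latter in the manner
of Gasper and Schlosser~\cite{GS}, who applied a case of Krattenthaler's
matrix inverse~\cite{Kr} to known summations and read the resulting
expansions as $q$-integrals. We invert a telescoping sum and take
$q$-integrals of the outcome. This replaces the Hankel matrix by an
equivalent matrix whose two triangles are given by explicit sums. From
these sums we read off the order of each entry at each root of unity, and
the irrationality results follow.

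\section{Preliminaries}\label{secpre}

\subsection{$q$-Numbers and the series to be studied}

The base $q$ is either an indeterminate or a complex number with
$0<|q|<1$. We write
\begin{equation*}
\{k\}=q^{-k}-q^k,\qquad U_k=\frac{\{k\}}{\{1\}},\qquad
V_k=q^{-k}+q^k=\frac{\{2k\}}{\{k\}},\qquad y_k=V_{2k}.
\end{equation*}
The variables $x$ and $y$ are always related by $y=x^2+x^{-2}$, and
$\theta=x\,d/dx$. Note that
\begin{equation}\label{ydiff}
y_l-y_k=\{l+k\}\{l-k\},\qquad
y_l-y=q^{-2l}(1-q^{2l}x^2)(1-q^{2l}x^{-2}).
\end{equation}
The symbol $[\,\cdot\,]$ stands for $1$ if the enclosed statement is true,
and for $0$ otherwise.

We treat two cases together, labelled by $\kappa\in\{1,2\}$, and from now
on we put $s=2\kappa+3$. A primed sum runs over the positive integers
$m\equiv\kappa\pmod2$. Fix integers $a_1,a_2,a_3$, not all zero, and define
\begin{align*}
\alpha(m)&=a_1\{1\}+a_2\{1\}^3\binom{(m+1)/2}2
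+a_3\{1\}^5\binom{(m+3)/2}4&&\text{if $\kappa=1$},\\
\alpha(m)&=\{2\}\big(a_1(m/2)^2+a_2(m/2)^4+a_3(m/2)^6\big)
&&\text{if $\kappa=2$}.
\end{align*}
Thus $\alpha$ is a nonzero even polynomial of degree at most $s-1$, whose
values at the integers $m\equiv\kappa\pmod 2$ lie in $\Z[q^{\pm1}]$.
If $\kappa=2$, then $\alpha(0)=0$. The rational function
\begin{equation*}
h(x)=\psum_m\alpha(m)x^m=\alpha(\theta)\,\frac{x^\kappa}{1-x^2}
\end{equation*}
has a pole at $x=1$, and satisfies
\begin{equation}\label{hprop}
\begin{gathered}
(1-x^2)^sh(x)\in\Z[q^{\pm1},x],\\
h(1/x)=-h(x),\qquad h(-x)=(-1)^\kappa h(x).
\end{gathered}
\end{equation}
We put
\begin{equation*}
h_k=h(q^k),\qquad H_k=h_1+\dots+h_k,\qquad
\mu_m=\alpha(m)\,\frac{1+q^m}{1-q^m},
\end{equation*}
where $H_0=0$ and $m\equiv\kappa\pmod2$, $m\ne0$. The quantities $h_k$,
$\mu_m$, $y_k$ and $V_k^{2-\kappa}$ are rational functions of $q^\kappa$
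over $\Q$, unchanged by $q\mapsto1/q$. Hence they are rational functions of
$q^\kappa+q^{-\kappa}$.

If $\kappa=1$, the binomial theorem gives
$h_k=a_1U_k^{-1}+a_2U_k^{-3}+a_3U_k^{-5}$. If $\kappa=2$, we can sum over
$k$ first. In this way we get, for $|q|<1$,
\begin{equation}\label{Xval}
\sum_{k=1}^\infty h_k=
\begin{cases}
\sum_{k\ge1}\big(a_1U_k^{-1}+a_2U_k^{-3}+a_3U_k^{-5}\big)
&\text{if $\kappa=1$},\\[.3em]
\{2\}\big(a_1\zeta_{q^2}(3)+a_2\zeta_{q^2}(5)+a_3\zeta_{q^2}(7)\big)
&\text{if $\kappa=2$}.
\end{cases}
\end{equation}

\subsection{Cyclotomic polynomials}

Let $\Phi_e$ be the $e$th cyclotomic polynomial, and $\varphi(e)$ its
degree. The M\"obius product for $\Phi_e$ shows that, for $0<|w|<1$,
\begin{equation}\label{Phibound}
|\Phi_e(w)|=|w|^{\varphi(e)}\,|\Phi_e(1/w)|\le\prod_{k\ge1}(1-|w|^k)^{-1}.
\end{equation}
We shall also use the classical asymptotic formulas
\begin{equation}\label{mertens}
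\sum_{d\le T}\varphi(d)\sim\frac{3T^2}{\pi^2},\qquad
\sum_{d\le T,\ d\text{ odd}}\varphi(d)\sim\frac{2T^2}{\pi^2}.
\end{equation}

\subsection{Inverse relations}

If the lower-triangular matrices $(f_{jk})$ and $(g_{kl})$ are mutually
inverse, then for each fixed $i$
\begin{equation}\label{inv}
\sum_{j=i}^kg_{kj}\,r_j=b_k\quad(k\ge i)\qquad\Longleftrightarrow\qquad
\sum_{k=i}^jf_{jk}\,b_k=r_j\quad(j\ge i).
\end{equation}

\begin{Lemma}[Krattenthaler~\cite{Kr}]\label{kmi}
For indeterminates $b_l$, $c_l$ and $D$, the lower-triangular matrices
with entries
\begin{equation*}
\frac{\prod_{l=k}^{j-1}(b_l-D/c_k)(b_l-c_k)}
{\prod_{l=k+1}^j(c_l-D/c_k)(c_l-c_k)}\qquad(j\ge k)
\end{equation*}
and
\begin{equation*}
\frac{(b_ic_i-D)(b_i-c_i)}{(b_kc_k-D)(b_k-c_k)}\,
\frac{\prod_{l=i+1}^k(b_l-D/c_k)(b_l-c_k)}
{\prod_{l=i}^{k-1}(c_l-D/c_k)(c_l-c_k)}\qquad(k\ge i)
\end{equation*}
are mutually inverse.
\end{Lemma}

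The quadratic factors in this lemma match those in \eqref{ydiff}.
We need only the following classical limiting case.

\begin{Corollary}\label{corinv}
The lower-triangular matrices with entries
\begin{equation*}
f_{jk}=\prod_{l=k+1}^j\frac1{y_l-y_k},\qquad
g_{ki}=\prod_{l=i}^{k-1}\frac1{y_l-y_k}\qquad(j\ge k\ge i\ge1)
\end{equation*}
are mutually inverse.
\end{Corollary}

\begin{proof}
Take $c_l=q^{2l}$, $D=1$ and $b_l=b$ in Lemma~\ref{kmi}, so that
$(c_l-1/c_k)(c_l-c_k)=c_l(y_l-y_k)$. Conjugate both matrices by the diagonal
matrix with entries $b^{-2j}c_1\cdots c_j$, and let $b\to\infty$.
\end{proof}

\section{Expansions of some $q$-integrals}\label{secqint}

For $i,j\ge1$, let
\begin{equation*}
R_{ij}(y)=\frac{\prod_{l=1}^{i-1}(y_l-y)}{\prod_{l=1}^{j}(y_l-y)}.
\end{equation*}
This is a polynomial if $i>j$. Otherwise it has the following partial
fraction expansion.

\begin{Lemma}\label{lemexp}
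If $i\le j$, then
\begin{equation}\label{expid}
R_{ij}(y)=\sum_{k=i}^j\frac{f_{jk}\,g_{ki}}{y_k-y}.
\end{equation}
\end{Lemma}

\begin{proof}
Fix $k\ge i$, and let $t_j=\prod_{l=i}^{j-1}(y_l-y_k)/(y_l-y)$. We have
$t_i=1$, $t_{k+1}=0$, and $t_j-t_{j+1}=t_j(y_k-y)/(y_j-y)$. Summing over
$i\le j\le k$ and multiplying by $g_{ki}/(y_k-y)$, we get
\begin{equation*}
\sum_{j=i}^kg_{kj}\,R_{ij}(y)=\frac{g_{ki}}{y_k-y}.
\end{equation*}
Now apply \eqref{inv} and Corollary~\ref{corinv}.
\end{proof}

Let $0<|q|<1$, and let $R(y)$ be a rational function whose finite poles
lie among $y_1,y_2,\dots$. In the annulus $|q|<|x|<|q|^{-1}$ we can write
\begin{equation*}
\widehat R(x):=(x^\kappa-x^{-\kappa})R(y)=\psum_m r_m\,(x^m-x^{-m}).
\end{equation*}
We define
\begin{equation}\label{Ldef}
\cL(R)=\psum_m\mu_m\,r_m.
\end{equation}
This is a $q$-integral in which the end point has half weight. Indeed, if
$\Theta(x)=\sum_m'\alpha(m)r_mx^m$, then
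\begin{equation*}
\cL(R)=\Theta(1)+2\sum_{k\ge1}\Theta(q^k)
=\frac2{1-q}\int_0^1\frac{\Theta(x)}x\,d_qx-\Theta(1).
\end{equation*}

\begin{Theorem}\label{thA}
Let $X=\sum_{k\ge1}h_k$ and
\begin{equation}\label{xi}
\xi_k=\frac{2X-H_k-H_{k-1}}{V_k^{2-\kappa}}.
\end{equation}
Then $A_{ij}=\cL(R_{ij})$ is given by
\begin{subequations}\label{Aid}
\begin{align}
A_{ij}&=\sum_{k=i}^j\xi_k\prod_{\substack{l=i\\l\ne k}}^j
\frac1{\{l+k\}\{l-k\}}&&\text{if $i\le j$},\label{Aup}\\
A_{ij}&=\psum_{m\le2(i-j-1)+\kappa}\mu_m\,r_m&&\text{if $i>j$},\label{Alow}
\end{align}
\end{subequations}
where $r_m\in\Z[y_1,y_2,\dots]$ is the coefficient of $x^m$ in
$(x^\kappa-x^{-\kappa})\prod_{j<l<i}(y_l-y)$.
\end{Theorem}

\begin{proof}
Equation \eqref{Alow} is the definition. By \eqref{ydiff} and the geometric
series,
\begin{equation*}
\frac{x^\kappa-x^{-\kappa}}{y_k-y}
=V_k^{\kappa-2}\psum_mq^{km}(x^m-x^{-m}).
\end{equation*}
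Since $\sum_m'\mu_mq^{km}=h_k+2\sum_{l>k}h_l$, it follows that
$\cL(1/(y_k-y))=\xi_k$. Applying $\cL$ to \eqref{expid} gives \eqref{Aup}.
\end{proof}

Now fix $n\ge1$, and put $A=(A_{ij})_{1\le i,j\le n}$ and
$\Pi(y)=\prod_{l=1}^n(y_l-y)$. Then $R_{ij}=p_i\tilde p_j/\Pi$, where
\begin{equation*}
p_i=\prod_{l=1}^{i-1}(y_l-y),\qquad\tilde p_j=\prod_{l=j+1}^n(y_l-y).
\end{equation*}
Each of the families $(p_i)$ and $(\tilde p_j)$ has one member of each degree
$0,\dots,n-1$, with leading coefficient $\pm1$. Expanding the powers of $y$
in these families, we obtain matrices $B$ and $C$ over $\Z[y_1,\dots,y_n]$
such that the Hankel matrix $G=(\cL(y^{a+b}/\Pi))_{0\le a,b<n}$ satisfies
\begin{equation}\label{GBAC}
G=BAC.
\end{equation}
The matrix $G$ is suited to analytic estimates, and $A$ to arithmetic ones.
We begin with $G$.

\begin{Theorem}\label{thsmall}
Let $0<|q|<1$, with $q^\kappa$ real. There is an integer $\nu\ge0$ such that,
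for every $n>\nu$, the matrix $G$ has a minor $M$ of order $n-\nu$ with
\begin{equation*}
0<|M|\le|q|^{n^3}\exp(O(n^2)).
\end{equation*}
Both $\nu$ and the implied constant are independent of $n$.
\end{Theorem}

\begin{proof}
On the circle $|x|=|q|^{-1/2}$, equation \eqref{ydiff} gives
$|y_l-y|\ge|q|^{-2l}(1-|q|^{2l-1})^2$. By Cauchy's inequality, the
coefficients $r_m$ belonging to $y^{a+b}/\Pi$ are therefore at most
$|q|^{n^2+m/2}\exp(O(n))$ in modulus. As $\mu_m=O(m^{s-1})$, every entry of
$G$ is at most $|q|^{n^2}\exp(O(n))$ in modulus. This proves the upper bound
for all minors of order $n-\nu$, whenever $\nu$ is fixed.

To find a nonzero minor, consider
\begin{equation*}
K(x)=\psum_m\mu_mx^m=h(x)+2\psum_m\frac{\alpha(m)q^m}{1-q^m}\,x^m.
\end{equation*}
This function has real Taylor coefficients, and is meromorphic in
$|x|<|q|^{-1}$. Its only poles there are $x=\pm1$, of order at most $s$.
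By \eqref{Ldef}, $-\cL(R)$ is the mean value of $\widehat RK$ on any circle
$|x|=\rho$ with $|q|<\rho<1$. If $R$ is divisible by
$(y-2)^s=(x-1/x)^{2s}$, we may take $\rho=1$. Since
$\widehat R(1/x)=-\widehat R(x)$, we then obtain
\begin{equation}\label{Lint}
\cL(R)=\int_0^{2\pi}R(2\cos2t)\,\omega(t)\,dt,\qquad
\omega(t)=\frac{K(e^{it})-K(e^{-it})}{2\pi i}\,\sin\kappa t.
\end{equation}
The function $\omega$ is real, even, $\pi$-periodic, and meromorphic near
the real axis. It is not identically zero, because $K(x)-K(1/x)$ has the
same principal part as $2h(x)$ at $x=1$, by \eqref{hprop}. Hence $\omega$,
as a function of $y=2\cos2t\in(-2,2)$, changes sign only finitely often.

Choose a nonzero real polynomial $S(y)$, divisible by $(y-2)^s$, such that
$S(2\cos2t)\,\omega(t)\ge0$, and let $\nu=\deg S$. The numbers $y_l$ are real
with $|y_l|>2$, so $\Pi$ has constant sign on $[-2,2]$. By \eqref{Lint},
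$\cL(p\cdot pS/\Pi)\ne0$ for every nonzero real polynomial $p$ of degree
less than $n-\nu$. Thus the first $n-\nu$ rows of the real matrix $G$ are
linearly independent.
\end{proof}

\section{Poles at roots of unity}\label{secpoles}

In this section $q$ is an indeterminate and $X$ is a fixed integer. We use
\eqref{xi}, \eqref{Aid} and \eqref{GBAC} as the \emph{definitions} of $A$
and $G$. Their entries then lie in the ring obtained from $\Z[q^{\pm1}]$
by inverting the cyclotomic polynomials.

Let $\eta$ be a root of unity, let $d$ be the order of $\eta^2$, and let $v$
denote the order of vanishing at $q=\eta$. Thus $v(\{k\})=[d\mid k]$ for
$k\ne0$. We distinguish three types of roots:
\begin{itemize}
\item[(A)] $\kappa=1$, and $\eta$ has odd order (which is then $d$);
\item[(B)] $\kappa=1$, and $\eta$ has even order (which is then $2d$);
\item[(C)] $\kappa=2$, and $\eta$ is arbitrary.
\end{itemize}
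The \emph{layer} of a positive integer $l$ is $\lfloor2l/d\rfloor$. If
$d\nmid2k$, then each layer contains exactly one integer $l$ with
$l\equiv\pm k\pmod d$, and only one of the two signs applies to it. If
$d\mid2k$, then these integers are the numbers $l=Td/2$ with
$T\equiv2k/d\pmod2$, and both signs apply.

\begin{Lemma}\label{lementry}
Let $i$ and $j$ lie in the layers $I$ and $J$, respectively. Then
\begin{equation*}
-v(A_{ij})\le c(I,J)+[d\mid2i],
\end{equation*}
where $c(I,J)$ is given by the following table.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c|c}
&$I\le J,\ J\ge2$&$I\le J\le1$&$I>J$\\\hline
\textup{(A)}&$5+J-I$&$0$&$1$\\
\textup{(B)}&$5+J-I$&$J-I$&$\min(0,\,5+J-I)$\\
\textup{(C)}&$7+J-I$&$0$&$\min([I\ge J+2],\,7+J-I)$
\end{tabular}
\end{center}
\end{Lemma}

\begin{proof}
Put $\varepsilon=[d\mid2i]$. We proceed in four steps.

\emph{Step 1: the upper triangle.} Let $i\le k\le j$. We claim that
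\begin{equation}\label{count1}
v\Big(V_k^{2-\kappa}\prod_{\substack{l=i\\l\ne k}}^j\{l+k\}\{l-k\}\Big)
\le J-I+\varepsilon.
\end{equation}
If $d\nmid2k$, then $v(V_k)=0$. The interval $[i,j]$ meets $J-I+1$ layers, so
it contains at most $J-I$ integers $l\ne k$ with $l\equiv\pm k\pmod d$, and
each of them contributes $1$. If $d\mid2k$, the relevant $l$, including $k$
itself, are of the form $Td/2$, with $T$ of fixed parity and
$I+1-\varepsilon\le T\le J$. Their number $N$ is at most
$(J-I+1+\varepsilon)/2$, and the left-hand side of \eqref{count1} is at most
$1+2(N-1)$. This proves the claim.

By \eqref{hprop} we have $v(h_l)\ge-s[d\mid l]$. Moreover, $j\ge d$ is
equivalent to $J\ge2$. Hence \eqref{Aup} gives
\begin{equation*}
-v(A_{ij})\le s\,[J\ge2]+J-I+\varepsilon\qquad(i\le j).
\end{equation*}

\emph{Step 2: a cancellation for types \textup{(A)} and \textup{(C)}.}
Let $i\le j<d$. We show that $v(A_{ij})\ge0$. The $\xi_k$ in \eqref{Aup} are
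regular at $\eta$; for type (A) this uses that $d$ is odd. The $k$th term is
therefore regular, unless $k'=d-k$ is different from $k$ and lies in $[i,j]$.
In that case $v(y_{k'}-y_k)=1$, and the terms with indices $k$ and $k'$ add
up to
\begin{equation}\label{pair}
\frac1{y_{k'}-y_k}\left(\frac{\xi_k}{W(y_k)}-\frac{\xi_{k'}}{W(y_{k'})}\right),
\qquad W(y)=\prod_{\substack{l=i\\l\ne k,k'}}^j(y_l-y).
\end{equation}
At $q=\eta$ we have $W(y_k)=W(y_{k'})\ne0$. Also $h_{d-l}=-h_l$ there for
$0<l<d$, by \eqref{hprop}: for type (A) we have $\eta^d=1$, while for type
(C) we have $\eta^d=\pm1$ and $h$ is even. It follows that, at $q=\eta$,
\begin{equation*}
H_{d-1}=0,\qquad H_{d-k}=H_{k-1},\qquad H_{d-k-1}=H_k.
\end{equation*}
For type (A) we also have $V_{d-k}=V_k$ at $\eta$. Thus $\xi_k$ and
$\xi_{k'}$ agree at $\eta$, and \eqref{pair} is regular.

\emph{Step 3: the lower triangle.} Let $i>j$. In \eqref{Alow} we have
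$v(r_m)\ge0$ and $v(\mu_m)\ge-[\eta^m=1]$. For type (A), a pole requires
$d\le m\le2(i-j)-1$, and hence $I>J$. For type (B) there is no pole, because
$m$ is odd. For type (C), a pole requires $2d\le m\le2(i-j)$, and hence
$I\ge J+2$. In particular, $v(A_{ij})\ge0$ if $i>j$ and $I=J$.

\emph{Step 4: vanishing for types \textup{(B)} and \textup{(C)}.}
It remains to show, for these two types and $I>J$, that
\begin{equation}\label{gain}
v(A_{ij})\ge I-J-s-\varepsilon.
\end{equation}
Write $\widehat R(x)=\widehat R_{ij}(x)=\sum_{m\in\Z}r_mx^m$. As $r_m$ and
$\mu_m$ are odd in $m$, we have $A_{ij}=\frac12\sum_{m\ne0}\mu_mr_m$.
Substitute $q=\eta e^z$. For $m\equiv\kappa\pmod2$, $m\neq0$,
\begin{equation*}
\frac{1+q^m}{1-q^m}=\sum_{b\ge-1}\beta_b(m)\,(mz)^b,
\end{equation*}
where $\beta_b(m)$ depends only on $m$ modulo $2d$. The term $b=-1$ occurs
only for type (C), and then the polynomial $\alpha(m)$ is divisible by $m$.
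Expand each $\beta_b(m)$ as a linear combination of the powers $\tau^m$,
where $\tau^{2d}=1$. Since $r_0=0$, this expresses $A_{ij}$ as a $z$-adically
convergent combination, with coefficients in $\mathbb C[[z]]$, of the
quantities
\begin{equation}\label{local}
z^b\,(\theta^{a+b}\widehat R)(\tau),\qquad
0\le a\le s-1,\quad a+b\ge0,\quad\tau^{2d}=1.
\end{equation}

By \eqref{ydiff}, $\widehat R$ is the product of a Laurent polynomial in $x$
and $q$ and of the factors $1-q^{2l}x^{\pm2}$ with $j<l<i$. Write
$\tau^2=\eta^{2k}$, and let $N$ be the number of these factors that vanish at
$(x,q)=(\tau,\eta)$. So $N$ counts the $l$ with $j<l<i$ and
$l\equiv\pm k\pmod d$, once for each sign that applies. If $d\nmid2k$, each
of the layers $J+1,\dots,I-1$ contributes $1$. If $d\mid2k$, each $T$ of the
right parity with $J<T\le I-\varepsilon$ contributes $2$. In both cases
$N\ge I-J-1-\varepsilon$. By Leibniz' rule, the order of \eqref{local} in $z$
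is at least $b+N-(a+b)\ge N-s+1$. This proves \eqref{gain}.
\end{proof}

We can now bound the denominators of the minors of $G$.

\begin{Theorem}\label{thden}
Fix $\nu\ge0$, and let $M$ be a minor of $G$ of order $n-\nu$. There are
nonnegative integers $E_1,\dots,E_{4n}$ such that
\begin{equation}\label{integral}
M\prod_{e=1}^{4n}\Phi_e(q)^{E_e}\in\Z[q^{\pm1}],
\end{equation}
and such that, as $n\to\infty$,
\begin{equation*}
\sum_eE_e=O(n^2\log n),\qquad
\sum_e\varphi(e)E_e\le(2\gamma_\kappa+o(1))\,n^3,
\end{equation*}
where
\begin{equation}\label{gamma}
\gamma_1=\frac{51805}{5292\,\pi^2}=0.9918\dots,\qquad
\gamma_2=\frac{2101}{216\,\pi^2}=0.9855\dots.
\end{equation}
\end{Theorem}

\begin{proof}
By \eqref{GBAC} and the Cauchy--Binet formula, $M$ is a
$\Z[q^{\pm1}]$-linear combination of minors of $A$ of order $n-\nu$. So it is
enough to bound the poles of these minors. If $d>2n$, Lemma~\ref{lementry}
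shows that no entry of $A$ has a pole at $\eta$.

Let $d\le2n$, and put $\lambda=2n/d$, $\ell=\lfloor\lambda\rfloor$ and
$\delta=d/n$. The indices $1,\dots,n$ lie in the layers $0,\dots,\ell$.
Suppose that we have weights $u_I$ and $w_J$, of size $O(\lambda)$, with
\begin{equation}\label{weights}
u_I+w_J\ge c(I,J)\qquad(0\le I,J\le\ell).
\end{equation}
In each term of a minor, the order of the pole is at most the sum of the
weights of the rows and columns used, plus the number of rows $i$ with
$d\mid2i$. There are at most $\lambda$ such rows, and the $2\nu$ omitted rows
and columns have total weight $O(\lambda)$. Each of the layers
$0,\dots,\ell-1$ contains $d/2+O(1)$ indices, and the layer $\ell$ contains
$(\lambda-\ell)d/2+O(1)$ of them. Consequently
\begin{equation}\label{vM}
-v(M)\le n\,\psi(\delta)+O(n^2/d^2)
\end{equation}
for any function $\psi$ satisfying
\begin{equation}\label{psi}
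\psi(\delta)\ge\frac\delta2\Big(\sum_{T=0}^{\ell-1}(u_T+w_T)
+(\lambda-\ell)(u_\ell+w_\ell)\Big).
\end{equation}

We choose the weights as follows. In the rows marked with an asterisk,
$w_0=w_1=0$ and the formula for $w_J$ applies to $J\ge2$. In the fourth row,
$t=\lfloor\ell/2\rfloor+3$.
\begin{center}
\small\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c|c}
type&$\ell$&$u_I$&$w_J$&$\psi(\delta)$\\\hline
(A)&$1$&$(0,1)$&$(0,0)$&$1-\delta/2$\\
&$2$&$(0,1,1)$&$(0,0,7)$&$8-15\delta/2$\\
$*$&$3,\dots,7$&$\max(\ell-1-I,1)$&$6+J-\ell$&$7-6\delta$\\
&$\ge8$&$\max(t-I,1)$&$\max(5+J-t,0)$&$1+(1+2\delta)^2/(2\delta)$\\\hline
(B)&$1$&$(0,0)$&$(0,1)$&$1-\delta/2$\\
&$2$&$(1,0,0)$&$(0,0,6)$&$6-11\delta/2$\\
$*$&$3,\dots,6$&$\max(\ell-2-I,0)$&$7+J-\ell$&$7-7\delta$\\
&$\ge7$&$-I$&$5+J$&$5$\\\hline
(C)&$1$&$(0,0)$&$(0,0)$&$0$\\
&$2$&$(0,0,1)$&$(0,0,9)$&$10-10\delta$\\
$*$&$3,\dots,7$&$\max(\ell-1-I,1)$&$8+J-\ell$&$9-8\delta$\\
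&$\ge8$&$-I$&$7+J$&$7$
\end{tabular}
\end{center}
Condition \eqref{weights} is checked by comparison with the table in
Lemma~\ref{lementry}. In the three marked rows, the expression in
parentheses in \eqref{psi} equals $7\lambda-12$, $7\lambda-14$ and
$9\lambda-16$, respectively. As $\lambda=2/\delta$, we have equality in
\eqref{psi} in these rows, and likewise in all others except the fourth.
In the fourth row we have $7\le t\le\ell$. With $t'=\ell+5-t$, the expression
in parentheses is
\begin{equation*}
\lambda+\binom t2+\binom{t'}2+(\lambda-\ell)\,t'
=\lambda+\frac{(\lambda+4)^2}4-
\begin{cases}(\lambda-\ell)^2/4&\text{if $\ell$ is even},\\
(\ell+1-\lambda)^2/4&\text{if $\ell$ is odd},\end{cases}
\end{equation*}
so that \eqref{psi} holds here too.

Denote the three functions $\psi$ on $(0,2]$ by $\psi_{\rm A}$,
$\psi_{\rm B}$, $\psi_{\rm C}$. Integrating over the ranges of $\delta$ that
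correspond to the rows of the table, in the same order, we find
\begin{align*}
\int_0^2\delta\,\psi_{\rm A}(\delta)\,d\delta
&=\frac13+\frac{25}{54}+\frac{335}{432}+\frac{11}{48}=\frac{389}{216},\\
\int_0^2\delta\,\psi_{\rm B}(\delta)\,d\delta
&=\frac13+\frac{61}{162}+\frac{2512}{3969}+\frac{10}{49}=\frac{4093}{2646},\\
\int_0^2\delta\,\psi_{\rm C}(\delta)\,d\delta
&=0+\frac{35}{81}+\frac{2515}{2592}+\frac7{32}=\frac{2101}{1296}.
\end{align*}

Let $E_e$ be the order of the pole of $M$ at the primitive $e$th roots of
unity, or $0$ if there is none. Then $E_e=0$ for $e>4n$, and
\eqref{integral} holds because the $\Phi_e$ are monic. By \eqref{vM} we have
$E_e=O(n^2/e)$, so that $\sum_eE_e=O(n^2\log n)$.

For each $d$ there are $2\varphi(d)$ roots $\eta$ such that $\eta^2$ has
order $d$. Of these, $\varphi(d)$ have odd order if $d$ is odd, and none if
$d$ is even. By \eqref{mertens}, the numbers of roots of types (A), (B), (C)
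with $d\le T$ are thus asymptotic to $2T^2/\pi^2$, $4T^2/\pi^2$ and
$6T^2/\pi^2$. We sum \eqref{vM} over all $\eta$. The error terms contribute
$O(n^2\log n)$. The functions $\delta\psi(\delta)$ are bounded and piecewise
polynomial, so partial summation shows that
$\limsup n^{-3}\sum_e\varphi(e)E_e$ is at most
\begin{equation*}
\frac4{\pi^2}\cdot\frac{389}{216}+\frac8{\pi^2}\cdot\frac{4093}{2646}
=2\gamma_1\qquad\text{or}\qquad
\frac{12}{\pi^2}\cdot\frac{2101}{1296}=2\gamma_2,
\end{equation*}
according as $\kappa=1$ or $\kappa=2$.
\end{proof}

\section{Irrational $q$-series}\label{secirr}

The constants in \eqref{gamma} are less than $1$. For $\kappa=1$ this yields
our main result.

\begin{Theorem}\label{th1}
Let $P$ be an integer with $|P|\ge3$. Then the four numbers
\begin{equation*}
1,\qquad Z_P(1),\qquad Z_P(3),\qquad Z_P(5)
\end{equation*}
are linearly independent over $\Q$. In particular, $Z_P(5)$ is irrational.
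\end{Theorem}

For $P=3$ we obtain the irrationality of \eqref{spec1}. For $P=-3$ we have
$U_k=(-1)^{k-1}F_{2k}$, so the alternating sum $\sum_k(-1)^kF_{2k}^{-5}$ is
irrational as well. Together with Fauzan's theorem~\cite{Fa}, which is the
case $P=2$, Theorem~\ref{th1} shows that $Z_P(5)$ is irrational for every
integer $P\ge2$.

The case $\kappa=2$ concerns the $q$-zeta values \eqref{zq}.

\begin{Theorem}\label{th2}
Let $P$ be an integer with $|P|\ge3$, and let $Q$ be defined by $Q+1/Q=P$ and
$|Q|<1$. Then the four numbers
\begin{equation*}
\sqrt{P^2-4},\qquad\zeta_Q(3),\qquad\zeta_Q(5),\qquad\zeta_Q(7)
\end{equation*}
are linearly independent over $\Q$.
\end{Theorem}

To obtain \eqref{spec2}, take $P=-3$, so that
$Q=(1-\sqrt5)/(1+\sqrt5)$. For $j\ge1$, Binet's formulas and the binomial
theorem give
\begin{equation*}
\frac{(-1)^{jk}L_k}{5^{j+1/2}F_k^{2j+1}}
=\frac{Q^{jk}(1+Q^k)}{(1-Q^k)^{2j+1}}
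=\frac2{(2j)!}\sum_{r\ge1}Q^{kr}\prod_{i=0}^{j-1}(r^2-i^2).
\end{equation*}
Summing over $k$, we see that in this case Theorem~\ref{th2} is equivalent to
the linear independence over $\Q$ of
\begin{equation*}
1,\qquad\sum_{k\ge1}\frac{(-1)^kL_k}{F_k^3},\qquad
\sum_{k\ge1}\frac{L_k}{F_k^5},\qquad\sum_{k\ge1}\frac{(-1)^kL_k}{F_k^7}.
\end{equation*}

\begin{proof}[Proof of Theorems~\ref{th1} and \ref{th2}]
Let $\kappa=1$ for the first theorem and $\kappa=2$ for the second. Choose
$q_0$ with $q_0^\kappa+q_0^{-\kappa}=P$ and $|q_0|<1$. Then $q_0^\kappa$ is
real. For $\kappa=1$, the $U_k$ of Section~\ref{secpre} at $q=q_0$ are those
of \eqref{ZP}. For $\kappa=2$, we have $q_0^2=Q$ and
$\{2\}=\pm\sqrt{P^2-4}$.

Suppose that the theorem in question is false. By \eqref{Xval}, there are
integers $a_1,a_2,a_3$, not all zero, for which $X=\sum_{k\ge1}h_k$, evaluated
at $q=q_0$, is an integer. Use this $X$ in Section~\ref{secpoles}. By
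Theorem~\ref{thA}, the matrix $G$ of that section specializes at $q=q_0$ to
the Hankel matrix of Section~\ref{secqint}. So by Theorem~\ref{thsmall} there
is, for all large $n$, a minor $M$ of order $n-\nu$ with
\begin{equation*}
0<|M(q_0)|\le|q_0|^{n^3}\exp(O(n^2)).
\end{equation*}
The entries of $A$, $B$ and $C$ are rational functions of
$q^\kappa+q^{-\kappa}$ over $\Q$. Hence $M(q_0)$ is a rational number.

The number $q_0$ is an algebraic unit. By Theorem~\ref{thden},
\begin{equation*}
\Lambda=M(q_0)\prod_e\Phi_e(q_0)^{E_e}
\end{equation*}
is therefore a nonzero algebraic integer in $\Q(q_0)$. Each conjugate of
$q_0$ has modulus $|q_0|$ or $|q_0|^{-1}$. As the norm of $q_0$ is $\pm1$,
each of these two values occurs for exactly half of the conjugates. We take
the geometric mean of $|\Lambda^\sigma|$ over the embeddings $\sigma$ of
$\Q(q_0)$ and use \eqref{Phibound}. This gives
\begin{equation*}
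1\le|M(q_0)|\;|q_0|^{-\frac12\sum_e\varphi(e)E_e}\exp(O(n^2\log n))
\le|q_0|^{(1-\gamma_\kappa+o(1))n^3}.
\end{equation*}
Since $\gamma_\kappa<1$, this is impossible for large $n$.
\end{proof}

\begin{Remark}
The proof uses in an essential way that the terms $h_k$ are rational
functions of the integer $P$, and that they are odd in $k$ in the sense of
\eqref{hprop}. The first property is the reason for the square root in
Theorem~\ref{th2}. We do not prove that $\zeta_Q(5)$ itself is irrational,
nor do we treat $\zeta_q(5)$ when $1/q$ is an integer. The second property
fails for $1/F_k^5$, so the full sum $\sum_kF_k^{-5}$ is not covered.
Finally, our bound for the denominators is too weak for $Z_P(7)$.
\end{Remark}

\end{document}
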